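# Exact Zero-Reachability Is Undecidable for Probabilistic Counter Systems and Solvency Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study whether the probability of reaching zero in a counter system can be compared with a given rational number. For one counter and no controller, this is known to be decidable. We show that it becomes undecidable when either restriction is dropped. In the controlled case, this holds even for solvency games, which have no control states: no algorithm decides whether a gambler with one unit of money and a finite menu of bets can keep the probability of ruin below a given bound. The same holds for optimal termination probabilities and times in one-counter Markov decision processes (MDPs), and for cost problems, partial and conditional expectations, and conditional value-at-risk in finite MDPs with integer weights. These MDP problems were known to be hard for the Positivity problem of linear recurrences. In the uncontrolled case, two counters suffice, even without zero tests. The technique used there also gives undecidability for probabilistic vector addition systems, lossy channel systems and noisy Turing machines, which answers a question of Abdulla, Ben Henda and Mayr.

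## I. Introduction

A *probabilistic multi-counter automaton (pMC)* has a finite control and $d$ non-negative counters, which it updates by randomly chosen rules. Brázdil, Kiefer, Kučera, Novotný and Katoen [8] studied the probability that some counter eventually becomes zero. They proved that, in every dimension, one can decide whether this probability equals one and approximate it to any precision. The third basic question about such a number is the following.

- *Threshold problem:* Given a rational $\theta$, is the probability smaller than, equal to, or larger than $\theta$?

Approximation does not answer this, because it never confirms equality. For $d=1$ the probability is definable in the first-order theory of the reals, so the problem is decidable [10], [11]. For several other standard infinite-state models, approximation algorithms are known and the threshold problem has remained open. We obtain the following results.

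**Two counters.** The threshold problem for zero-reachability in pMC is undecidable for every $d\ge2$ (Theorem 1). The same technique applies to control-state reachability in two-dimensional probabilistic vector addition systems with states (pVASS), probabilistic lossy channel systems with one channel, and noisy Turing machines (Theorem 2). The problem for these three models was posed in [1].

**One counter and a controller.** The threshold problem is undecidable for the optimal termination probability of one-counter MDPs, even when the counter changes direction only once. The construction also covers expected termination times and several optimization problems for finite MDPs with one integer weight (Theorem 3).

**Solvency games.** Our main result is that the controlled problem remains undecidable without control states (Theorem 4). A gambler starts with one unit of money and repeatedly chooses from finitely many bets. Each bet wins one unit or loses a bounded amount, and has positive expectation. The least achievable probability of ruin cannot be effectively compared with a rational number.

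Since these probabilities can be approximated, a reduction from the halting problem must produce an exactly known value for non-halting machines. This is the main difficulty in the controlled case. Bellman's equations can simulate a computation, but each maximization adds to the value a non-negative amount that depends on that computation. We arrange the simulation so that all these amounts are balanced exactly. In particular, a zero test is carried out by a timer, and its contribution is deducted when the timer is started, before the outcome is known.

**Related Work.** Solvency games were introduced by Berger, Kapur, Schulman and Vazirani [4], who showed that optimal play need not settle on one bet as wealth grows. One-counter MDPs were introduced in [7], and their termination values were shown to be approximable in [6]. The work closest to Theorem 3 is that of Piribauer and Baier [17], who proved Positivity-hardness for the problems considered there and left decidability open. We follow their overall layout, in which a random initial phase is followed by a recurrence indexed by the counter. The use of a common offset to simulate subtraction inside value iteration appears in [3]. Simulating machines by piecewise linear maps is classical [15]. To our knowledge, the exact balancing (Lemma 2) and the removal of control states (Section III-C) are new.

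Approximation algorithms for the models of Theorem 2 are given in [1], [18], and recent extensions are in [12], [13]. Noisy Turing machines originate in [2]. It is shown in [1] that the probabilities are not uniformly expressible in the theory of the reals, and that almost-sure reachability of a general upward-closed set is undecidable for pVASS. Our targets are single control states, for which the qualitative questions are decidable [1]. Gamarnik [14] proved undecidability results for stationary probabilities of random walks that can test their coordinates for zero.

Theorems 1 and 2 represent negative numbers as differences of probabilities. This idea goes back to Turakainen [20], and it is used to cancel noise in quantum circuits [19].

## II. Preliminaries

The *norm* of a linear form, or of a finite sequence, is the sum of the absolute values of its coefficients. We write $[E]$ for the indicator of a condition $E$.

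**Definition 1** (following [8]). A *$d$-dimensional pMC* has a finite set of control states and a finite set of rules $(p,\alpha,c,q)$ with positive integer weights, where $p,q$ are control states, $\alpha\in\{-1,0,1\}^d$ and $c\subseteq\{1,\dots,d\}$. The rule is *enabled* in a configuration $pv$, $v\in\mathbb N^d$, if $c$ is the set of zero components of $v$ and $v+\alpha\ge0$. It leads to $q(v+\alpha)$. In each step an enabled rule is chosen with probability proportional to its weight. If there is none, the configuration is unchanged. A *pVASS* is a pMC whose rules and weights do not depend on $c$.

A *stopping criterion* $\mathcal Z$ is a non-empty family of pairwise incomparable non-empty sets of counters. A run *reaches* $\mathcal Z$ if, at some moment, all counters of some member of $\mathcal Z$ are zero. We put $\mathcal Z_{all}=\{\{1\},\dots,\{d\}\}$. Unless stated otherwise, all counters of a pMC start at $1$.

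**Definition 2.** A *one-counter MDP* has a finite set $Q$ of control states, each with a finite non-empty set of *actions*. An action is a rational probability distribution on $\{-1,0,1\}\times Q$, which gives the counter change and the next state. The counter starts at $1$. A *strategy* chooses actions depending on the history, possibly at random. A run *terminates* when the counter becomes zero.

If the run continues through zero into negative values, we speak of an *integer-weighted MDP*. When it reaches an absorbing state, $W$ denotes the final counter value.

**Definition 3.** A *solvency game* is a finite non-empty set of finitely supported rational distributions on $\mathbb Z$, called *bets*. The wealth starts at $1$. In each round a strategy chooses a bet, and a sample from it is added to the wealth. *Ruin* occurs if the wealth is ever at most $0$.

A *Minsky machine* $M$ has two counters $c_1,c_2$, initially zero, and $|M|$ instructions of the forms

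- "increment $c_i$ and go to $k$";
- "if $c_i=0$ go to $k$, else decrement $c_i$ and go to $k'$";
- "halt".

Halting is undecidable [16]. We assume that $M$ empties its counters before it halts.

**Threshold problems.** A real-valued quantity attached to a class of systems *encodes halting* if, given $M$ and $\eta\in\{-1,1\}$, one can compute a system and a rational $\theta$ such that the quantity $V$ of this system satisfies

- $V=\theta$ if $M$ does not halt;
- $\eta\,(V-\theta)>0$ if $M$ halts.

## III. The Results

We state all results in terms of encoding halting, because of the following immediate fact.

**Observation 1.** *If a quantity $V$ encodes halting, then each of the problems $V<\theta$, $V\le\theta$, $V=\theta$, $V\ge\theta$ and $V>\theta$ is undecidable.*

### A. Zero-Reachability, Two Counters

A pVASS cannot check that a counter has its least admissible value. It can check the opposite, by decrementing and then incrementing the counter. We obtain a zero test by subtracting this check from the operation that does nothing.

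Fix $M$. We construct a two-dimensional pVASS $\mathcal A$ whose counter $i$ represents $c_i+1$. A *move of counter $i$* increments it with probability $2/3$ and decrements it with probability $1/3$. To *try $+i$* (or *try $-i$*) means to move counter $i$, continue if it went up (or down, respectively), and enter the state *quit* otherwise.

For every instruction $j$ and every *sign* $\sigma\in\{-1,1\}$, there is a control state $(j,\sigma)$, called a *checkpoint*. The run starts at the first instruction with sign $\sigma_0=-\eta$. At an increment instruction, $\mathcal A$ tries $+i$ and goes to $(k,\sigma)$. At a test instruction, it takes one of the following branches, each with probability $1/3$:

1. go to $(k,\sigma)$ with probability $2/9$, and to *quit* otherwise;
2. try $-i$, try $+i$, and go to $(k,-\sigma)$;
3. try $-i$ and go to $(k',\sigma)$.

A halting checkpoint leads to the state *yes* if its sign is $1$, and to *no* otherwise. The state *quit* leads to *yes* and to *no* with probability $1/2$ each. In *yes*, the automaton forever moves a uniformly chosen counter. In *no*, it keeps decrementing counter 1.

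Let $T$ be the first time at which a counter is zero, or the control is in *quit* or in a halting checkpoint. Each simulated instruction leads to *quit* with probability at least $1/3$, so $T$ is almost surely finite. Let $v_T$ be the counter vector at time $T$. Let $S$ be the current sign if the run is then in a halting checkpoint with both counters positive, and let $S=0$ otherwise.

**Lemma 1.** *There is $\omega\ge0$, positive iff $M$ halts, such that $\mathbb E[S\,g(v_T)]=\sigma_0\,\omega\,g(1,1)$ for every bounded function $g$.*

*Proof.* Consider the runs that complete $n$ instructions without visiting zero and are then at instruction $j$ with counters $v$. Let $\mu_n(j,v)$ be the probability of those with sign $1$ minus the probability of those with sign $-1$. The probabilities in the construction do not depend on the sign. Hence $\mu_{n+1}$ is obtained from $\mu_n$ by a fixed linear map, which we evaluate on a unit mass.

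An increment passes mass $2/3$ to the correct successor configuration. In a test with $c_i=0$, branches 2 and 3 quit or visit zero, and branch 1 passes mass $2/27$ to the correct successor. In a test with $c_i>0$, branches 1 and 2 pass masses $2/27$ and $-2/27$ to the same configuration. These cancel, and branch 3 passes mass $1/9$ to the correct successor.

Thus $\sigma_0\mu_n$ is a positive multiple of the unit mass at the $n$-th configuration of $M$, and it is zero after $M$ has halted. Summing over $n$ the masses at halting instructions proves the lemma. ∎

**Theorem 1.** *The probability of reaching $\mathcal Z_{all}$ in two-dimensional pVASS encodes halting. So does the probability of reaching $\mathcal Z$ in $d$-dimensional pMC, for every $d\ge2$ and every stopping criterion $\mathcal Z$.*

*Proof.* Put $h(v)=(1-2^{-v[1]})(1-2^{-v[2]})$. A move of either counter preserves the expectation of $h$, and $h$ vanishes when a counter is zero. Optional stopping gives $\mathbb E[h(v_T)]=h(1,1)=1/4$.

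In the state *yes*, almost every run that avoids zero has both counters tending to infinity. So $h(v)$ is the probability of avoiding zero from *yes* with counters $v$. The probability that $\mathcal A$ avoids zero is therefore
$$\mathbb E\Big[\frac{1+S}{2}\,h(v_T)\Big]=\frac{1+\sigma_0\omega}{8},$$
by Lemma 1. Hence $\mathcal Z_{all}$ is reached with probability $(7+\eta\omega)/8$, and we take $\theta=7/8$.

For general $d$ and $\mathcal Z$, leave the additional counters at $1$ while all counters are positive. Once some counter is zero, decrement all positive counters until they are zero. Then $\mathcal Z$ is reached iff $\mathcal Z_{all}$ is reached. ∎

Cancellation can also remove the effects of message loss and noise. The two further models in the next theorem are defined in Appendix A, where the theorem is proved.

**Theorem 2.** *The probability of reaching a given control state encodes halting, with $\theta=1/2$, in each of the following classes:*

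*(a) two-dimensional pVASS;*

*(b) probabilistic lossy channel systems with one channel and three messages, for every fixed loss rate in $(0,1)$;*

*(c) probabilistic noisy Turing machines with one tape, for every fixed noise rate in $(0,1)$.*

### B. Zero-Reachability, One Counter and a Controller

The next lemma underlies both remaining theorems. It simulates $M$ by maxima of linear forms. Each variable $x[i]$ has a *shadow* $\bar x[i]$, also computed by such a maximum, and the discounted sum of the two is known in advance.

**Lemma 2.** *Let $M$ and $\eta$ be given. Let $m,N$ be positive integers with $(N+4)|M|\le2^{m-8}$, and let $\rho=2^{-N}$. One can compute a rational vector $x_1$ and maps $F,\bar F:\mathbb R^m\to\mathbb R^m$, each component of which is a maximum of finitely many rational linear forms of norm at most $12m$, such that the following holds. Put*
$$x_{n+1}=F(x_n),\qquad \bar x_1=\mathbf 1-x_1,\qquad \bar x_{n+1}=\bar F(x_n),$$
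$$\Delta_i=\sum_{n\ge1}\rho^{\,n-1}\big(x_n[i]+\bar x_n[i]-1\big).$$
*Then:*

*(a) $x_n,\bar x_n\in[0,1]^m$ and $x_n[1]=1$ for all $n\ge1$;*

*(b) $\Delta_i=0$ for all $i<m$;*

*(c) $\Delta_m=0$ if $M$ does not halt, and $\eta\Delta_m>0$ if $M$ halts.*

The proof is at the end of Section III. In this subsection we use the lemma with $N=m$, where $m$ is large enough for its hypothesis and for $192m^2\rho\le1$.

Let $\hat x_n\in[0,1]^{2m}$ be the concatenation of $x_n$ and $\bar x_n$. For $1\le j\le2m$, Lemma 2 gives a finite set $\mathcal L_j$ of linear forms on $\mathbb R^{2m}$ with
$$\hat x_{n+1}[j]=\max_{\ell\in\mathcal L_j}\ell(\hat x_n).$$
We extend this to $j=0$ by putting $\hat x_n[0]=0$ and $\mathcal L_0=\{0\}$.

Let the *payoff* $\varphi(W)$ be one of $\pm[W\le0]$, $\pm\max(W,0)$ and $\min(W,0)$. There are distributions $\mu^+,\mu^-$ on $\{0,1,2\}$ and a rational $\kappa>0$ such that
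$$\sum_{J=0}^{2}\big(\mu^+(J)-\mu^-(J)\big)\varphi(n-J)=\kappa\,[n=1]\qquad(n\in\mathbb Z).\tag{1}$$
For $[W\le0]$, take $\mu^+=\delta_1$, $\mu^-=\delta_0$ and $\kappa=1$. For $\max(W,0)$, take $\mu^+=(\delta_0+\delta_2)/2$, $\mu^-=\delta_1$ and $\kappa=1/2$. Negating $\varphi$ exchanges $\mu^+$ and $\mu^-$. The choice for $-\max(W,0)$ also serves for $\min(W,0)=W-\max(W,0)$.

We define an integer-weighted MDP $\mathcal D_\varphi$. Its initial state increments the counter and then, with probability $1/2$ each, repeats or enters state $0$. The states $0,\dots,2m$ form the *core*. The actions of core state $j$ are the forms $\ell\in\mathcal L_j$. Action $\ell$ decrements the counter and does one of the following, each with probability $1/2$.

- It stays in the core. The next state is $k\ge1$ with probability $\frac1{4m}+4\rho\,\ell[k]$, where $\ell[k]$ is the $k$-th coefficient of $\ell$. With the remaining probability it is $0$.
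- It leaves the core. A number $J$ is drawn from $\hat x_1[j]\,\mu^++(1-\hat x_1[j])\,\mu^-$, and the absorbing state *stop* is reached after $J$ further decrementing steps.

The first item defines a distribution because $4\rho\cdot12m\le\frac1{4m}$.

**Lemma 3.** *There is a rational $B$, depending only on $\varphi$, such that in $\mathcal D_\varphi$*
$$\sup\ \mathbb E[\varphi(W)]=B+\frac{\kappa}{48m}\Big(\frac m{1-\rho}+\Delta_m\Big),$$
*where the supremum is over all strategies.*

*Proof.* Put $\psi(n)=\sum_J\mu^-(J)\varphi(n-J)$ and $B_n=\sum_{k\ge0}2^{-k-1}\psi(n-k)$. Let $V_n(j)$ be the optimal expected payoff from core state $j$ with counter value $n+1$. By (1), leaving the core from this configuration has expected payoff $\psi(n)+\kappa\,\hat x_1[j]\,[n=1]$. For $n\le0$ this does not depend on $j$, so $V_n(j)=B_n$.

Write $S_n=\sum_{k=1}^{2m}\hat x_n[k]$ and $\lambda_n=\frac\kappa2(2\rho)^{n-1}$. We claim that for $n\ge1$,
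$$V_n(j)=o_n+\lambda_n\hat x_n[j],\qquad\text{where}\quad o_n=B_n+\frac1{4m}\sum_{k=1}^{n-1}2^{k-n}\lambda_kS_k .$$
For $n=1$, we have $V_1(j)=\frac12(\psi(1)+\kappa\hat x_1[j])+\frac12B_0$, as required. If the claim holds for $n$, Bellman's equation gives
$$V_{n+1}(j)=\frac{\psi(n+1)}2+\frac12\Big(o_n+\frac{\lambda_nS_n}{4m}+4\rho\lambda_n\max_{\ell\in\mathcal L_j}\ell(\hat x_n)\Big)=o_{n+1}+\lambda_{n+1}\hat x_{n+1}[j].$$

The core is entered in state $0$, and with counter value $n+1$ with probability $2^{-n}$. Hence the optimal value is
$$\sum_{n\ge1}2^{-n}o_n=\sum_{n\ge1}2^{-n}B_n+\frac1{12m}\sum_{k\ge1}2^{-k}\lambda_kS_k=B+\frac\kappa{48m}\sum_{k\ge1}\rho^{k-1}S_k ,$$
where $B=\frac13\sum_{n\in\mathbb Z}2^{-|n-1|}\psi(n)$. The number $B$ is rational because $\psi$ has rational values and is affine on each side outside a finite interval. By Lemma 2(b), the last sum equals $m/(1-\rho)+\Delta_m$. ∎

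**Theorem 3.** *Each of the following quantities encodes halting:*

*(a) the maximal and the minimal termination probability of a one-counter MDP;*

*(b) the maximal and the minimal probability of $W\le0$ in an integer-weighted MDP;*

*(c) the maximal and the minimal expected termination time of a one-counter MDP;*

*(d) in an integer-weighted MDP with an absorbing state goal, the maximal partial expectation $\mathbb E\big[W\cdot[\text{goal is reached}]\big]$ and the maximal conditional expectation $\mathbb E[W\mid\text{goal is reached}]$;*

*(e) the maximal conditional value-at-risk of $W$ at level $1/2$, that is, the mean of the lower half of the distribution of $W$.*

*Proof.* Part (b) follows from Lemmas 2(c) and 3 with $\varphi=\pm[W\le0]$. The counter of $\mathcal D_\varphi$ never increases after the initial phase. So a run terminates iff $W\le0$, which gives (a). The remaining parts are derived from Lemma 3 in Appendix B. ∎

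Part (a) includes *energy objectives*, which ask that the counter stay positive forever.

### C. Zero-Reachability, Solvency Games

Now we remove the control states. We first write the vectors of Lemma 2 into a single sequence of numbers, which satisfies one recurrence that does not depend on the position. Then we turn this recurrence into the optimality equation of a solvency game.

For a positive integer $m$, put
$$P=4m+1,\qquad \Gamma=48m,\qquad L=3P+2m,\qquad R=(1+\Gamma)^L,$$
$$e=\lceil\log_2(8R^2)\rceil,\qquad r=2^{-e},\qquad N=Pe .$$
Since $N=O(m^2\log m)$, we can find $m$ with $(N+4)|M|\le2^{m-8}$. Apply Lemma 2 with these $m$ and $N$, and note that $\rho=r^P$.

Define $y:\mathbb Z\to\mathbb Q$ as follows.

- $y(0)=-1$.
- $y(n)=\Gamma$ for $1\le n\le2P$. These positions form the *preamble*.
- For $k\ge1$, *block $k$* consists of the positions $(k+2)P+j$ with $1\le j\le2m$. For $1\le i\le m$,
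$$y\big((k+2)P+2i-1\big)=1+r\,\bar x_k[i],\qquad y\big((k+2)P+2i\big)=1+x_k[i].$$
- All other values are zero.

A *filter* is a rational sequence $g(1),\dots,g(L)$, extended by zeros. Its *length* is the last index with a non-zero entry, or $0$ if there is none. We write $(g*y)(n)=\sum_k g(k)\,y(n-k)$.

**Lemma 4.** *One can compute a finite set $\mathcal G$ of filters such that*
$$y(n)=\max_{g\in\mathcal G}\,(g*y)(n)\qquad\text{for all }n\ge1.\tag{2}$$
*Moreover, every $g\in\mathcal G$ has norm at most $R-1$, satisfies $\sum_{k\le j}g(k)\le0$ for all $j$, and satisfies $\sum_{k\ge j}g(k)\le-1$ for all $j\geq1$ up to its length.*

*Proof.* We use three kinds of filters. The first is the zero filter. It satisfies $(g*y)(n)\le y(n)$ for $n\ge1$, with equality outside the preamble and the blocks.

The second is the *starting filter*, defined recursively by
$$g(n)=-y(n)+\sum_{k=1}^{n-1}g(k)\,y(n-k)\qquad(1\le n\le L).$$
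Since $y(0)=-1$, it satisfies $(g*y)(n)=y(n)$ for $1\le n\le L$. This covers the preamble and block 1. By induction, $g(1)=-\Gamma$ and $g(n)\le\Gamma g(n-1)$, so all its entries are at most $-1$. Thus $(g*y)(n)\le0\le y(n)$ for $n>L$. The bound $|g(n)|\le\Gamma\big(1+\sum_{k<n}|g(k)|\big)$ shows that its norm is at most $(1+\Gamma)^L-1$.

The third kind computes each block from the preceding one. If $Y_1,\dots,Y_{2m}$ are the entries of block $k$, then $1=Y_2/2$ and $x_k[i]=Y_{2i}-Y_2/2$. By Lemma 2, entry $j$ of block $k+1$ is therefore a maximum of finitely many linear forms $\ell(Y_1,\dots,Y_{2m})$. These forms do not depend on $k$, and their norms are at most $\frac12+\frac32\cdot12m\le\Gamma/2$. For each $j$ and each such $\ell$, take the filter given by
$$(g*y)(n)=\ell\big(y(p+1),\dots,y(p+2m)\big)-\Gamma y(p)-\Gamma y(p+2m+1),\qquad p=n-P-j.\tag{3}$$
Its first and last non-zero entries equal $-\Gamma$, at indices $2m+j$ and $P+j$. The entries between them have norm at most $\Gamma/2$. So the conditions on the norm and the partial sums hold.

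Call $p+1,\dots,p+2m$ the *window* of (3), and call $p$ and $p+2m+1$ its *guards*. If the window is block $k$, then $y$ vanishes at both guards and $n$ is position $j$ of block $k+1$. In this case (3) is at most $y(n)$, with equality for some $\ell$.

Suppose the window is not a block, and for the moment replace $y(0)$ by $0$. We show that (3) is at most $0$. This is clear if $y$ vanishes on the window. Otherwise the window meets an interval $I$ that is the preamble or a block. It meets only one, because these intervals are separated by at least $2m+1$ zeros. The interval $I$ has at least $2m$ positions and differs from the window, so it contains a guard. Let $b>0$ be the value of $y$ at this guard. All values on $I$ are at most $2b$, so (3) is at most $\frac\Gamma2\cdot2b-\Gamma b=0$.

Restoring $y(0)=-1$ adds at most $\Gamma$, and it matters only if $p\le0$. In that case $n\le P+2m\le2P$, so $y(n)=\Gamma$. Hence (3) is at most $y(n)$ for every $n\ge1$, and (2) follows. ∎

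The filters have negative entries, so they do not yet describe probabilities. We correct this by multiplying them all by one polynomial. Put
$$H(z)=1-R\,(z+z^2+\dots+z^L).$$
For $g\in\mathcal G$, let $G(z)=\sum_kg(k)z^k$, and define numbers $w_g(k)$ by
$$1-\sum_{k\ge1}w_g(k)\,z^k=H(rz)\big(1-G(rz)\big).\tag{4}$$

**Lemma 5.** *The sequence $w_g$ is non-negative, non-increasing and finitely supported, and $\sum_kw_g(k)\le1/2$.*

*Proof.* Let $K$ be the length of $g$. We have $w_g(k)=r^k\omega(k)$, where
$$\omega(k)=R\,[k\le L]+g(k)-R\sum_{j=k-L}^{k-1}g(j).$$
We apply Lemma 4. For $k\le L$, the sum is an initial partial sum of $g$, so $\omega(k)\ge R-(R-1)=1$. For $L<k\le L+K$, it is a final partial sum and $g(k)=0$, so $\omega(k)\ge R$. For $k>L+K$, we have $\omega(k)=0$. In all cases $\omega(k)\le2R^2\le1/(4r)$.

Hence $w_g(k+1)\le r^k/4\le w_g(k)$ for $k\le L+K$. Also $\sum_kw_g(k)\le\frac1{4(1-r)}\le\frac12$. ∎

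The solvency game has one bet for each $g\in\mathcal G$. Put $p_g=1/(1+w_g(1))$. The bet

- wins one unit with probability $p_g$;
- loses $k\ge1$ units with probability $p_g\big(w_g(k)-w_g(k+1)\big)$.

By Lemma 5, this is a finitely supported rational distribution. It loses at least $k$ units with probability $p_gw_g(k)$, so its mean is $p_g\big(1-\sum_kw_g(k)\big)\ge1/3$.

**Theorem 4.** *The minimal probability of ruin in solvency games encodes halting. This holds even if every bet has positive mean and wins at most one unit.*

*Proof.* Let $Y(z)=\sum_{n\ge0}y(n)z^n$. Define $D(n)$ by
$$\sum_{n\ge0}D(n)z^n=-\frac{Y(rz)}{H(rz)},$$
and put $D(n)=0$ for $n<0$. The sequence $y$ is bounded, and the coefficients of $1-H(rz)$ are non-negative with sum at most $1/2$. So the series converges absolutely at $z=1$. Moreover, $D(0)=1$.

Multiplying this series by (4) gives $(G(rz)-1)\,Y(rz)$. Comparing coefficients, we obtain for $n\ge1$
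$$D(n)-\sum_{k\ge1}w_g(k)D(n-k)=r^n\big((g*y)(n)-y(n)\big).\tag{5}$$
By (2), this is at most $0$ for every $g$, and equal to $0$ for some $g=g_n$. In particular, $D(n)\ge0$ by induction.

Put $U(n)=\sum_{j<n}D(j)$. The function $U$ is bounded and vanishes for $n\le0$. It satisfies $U(1)=1$ and tends to $U(\infty)=-Y(r)/H(r)$. If bet $g$ is placed at wealth $n\ge1$, the expected change of $U$ is $p_g$ times the left-hand side of (5). Hence $U$ of the wealth, stopped at ruin, is a bounded supermartingale under every strategy. It is a martingale under the strategy that plays $g_n$ at wealth $n$.

The bets are bounded and have mean at least $1/3$. By the strong law for martingales, under every strategy almost every run without ruin has wealth tending to infinity. So the probability of avoiding ruin is at most $U(1)/U(\infty)$, and the strategy $(g_n)$ attains this bound. The minimal probability of ruin is therefore
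$$1-\frac{H(r)}{-Y(r)}.$$

It remains to evaluate $Y(r)$. Positions $2i-1$ and $2i$ of block $k$ together contribute
$$r^{3P}\rho^{k-1}\Big(r^{2i-1}+2r^{2i}+r^{2i}\big(x_k[i]+\bar x_k[i]-1\big)\Big).$$
By Lemma 2(b), we get $-Y(r)=C-r^{3P+2m}\Delta_m$, where
$$C=1-\Gamma\sum_{n=1}^{2P}r^n-\frac{r^{3P}}{1-\rho}\sum_{i=1}^m\big(r^{2i-1}+2r^{2i}\big).$$
The number $C$ is a computable rational, and $C\ge1-\Gamma r/(1-r)>0$. Also $H(r)>0$ and $-Y(r)>0$.

Put $\theta=1-H(r)/C$. The minimal probability of ruin minus $\theta$ has the sign of $-\Delta_m$. Carrying out the construction with $-\eta$ in place of $\eta$ and applying Lemma 2(c) completes the proof. ∎

**A Proof of Lemma 2.** The $m$ variables are:

- the constant $x[1]=1$;
- $m-8$ bits, which encode a control state;
- a bit $f$, called the *flag*;
- four *registers* $a_1,a_2,b_1,b_2$ and a *timer* $t$;
- an *output* $u=x[m]$.

Between instructions of $M$, we maintain $a_i=2^{-c_i}$, $b_i=\rho^{c_i}$ and $t=f=0$. The vector $x_1$ represents the initial configuration of $M$ and has $u=1/2$. Constants in linear forms are understood as multiples of $x[1]$.

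*Case distinctions.* The control bits and the flag form the *mode* $\beta(x)\in\{0,1\}^{m-7}$. Suppose a linear form $\ell_\beta$ of norm at most $3$ is given for every mode $\beta$. We call the function $x\mapsto\ell_{\beta(x)}(x)$ *switched*.

For fixed $\beta$, the Hamming distance $\operatorname{dist}(\beta,\beta(x))$ is a linear form in $x$ of norm at most $2(m-7)$. For $x\in[0,1]^m$ with $x[1]=1$ and Boolean mode, we have $|\ell_\beta(x)|\le3$ for all $\beta$, and hence
$$\ell_{\beta(x)}(x)=\max_\beta\big(\ell_\beta(x)-6\operatorname{dist}(\beta,\beta(x))\big).$$
So on such vectors every switched function is a maximum of linear forms of norm at most $12m$.

*The map $F$.* An increment of $c_i$ uses a chain of $N$ control states. Each of them halves $b_i$, and the first also halves $a_i$. A decrement uses a similar chain that doubles these registers. Registers are otherwise unchanged. A decrement is executed only when $c_i\ge1$, so the registers stay in $[0,1]$.

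A test of $c_i$ uses four further control states.

1. *Load* sets $t:=a_i/2$ and goes to *delay*.
2. *Delay* goes to *probe*.
3. *Probe* goes to the zero branch if $f=1$, and to *wait* otherwise.
4. *Wait* repeats until $f=1$, and then enters the decrement chain.

Outside load states, the timer is updated by $t:=2t$ if $f=0$, and by $t:=0$ if $f=1$. The flag is always updated by
$$f:=\max(0,\;4t-1-3f).\tag{6}$$
A halting control state repeats forever. The output is updated by $u:=(1+\eta)/2$ in halting states and by $u:=1/2$ elsewhere. All updates are simultaneous.

Suppose a load state is visited at time $n$ with $c_i=c$. Then $t=2^{-c-1}$ at time $n+1$. The timer doubles, with $f=0$, until $t=1/2$ at time $n+c+1$. By (6), we have $(t,f)=(1,1)$ at time $n+c+2$, and $(t,f)=(0,0)$ one step later. The probe state is visited at time $n+2$, so it sees $f=1$ iff $c=0$. Thus the simulation is correct. Each load raises the flag exactly once, and the flag is raised at no other time.

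At most $(N+4)|M|$ control states are used, so $m-8$ bits suffice. Every update except (6) is switched, with forms of norm at most $2$; unused modes get the zero form. Update (6) is itself a maximum of forms of norm at most $8$. This defines $F$, and all $x_n$ lie in $[0,1]^m$.

*The map $\bar F$.* Consider a variable $x[i]$ other than $f$ and $u$, updated by the forms $\ell_\beta$. Its shadow is the switched function with the forms $x[1]-\ell_\beta$, which have norm at most $3$. Then $x_n[i]+\bar x_n[i]=1$ for all $n$, so $\Delta_i=0$.

The shadow $\bar f$ of the flag is the switched function that equals $1-\rho\,b_i$ in a load state for $c_i$, and $1$ in all other states. A load at time $n$ with $c_i=c$ then contributes two terms to $\sum_k\rho^{k-1}(f_k+\bar f_k-1)$:

- $-\rho^{n}\cdot\rho^{c+1}$, from the shadow at time $n+1$;
- $+\rho^{n+c+1}$, from the flag at time $n+c+2$.

These cancel. There are no other terms and the series converges absolutely, so its sum is zero. This proves (b).

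Finally, the shadow of $u$ is the constant $1/2$. All shadows lie in $[0,1]$, which completes (a). We have $\Delta_m=\sum_n\rho^{n-1}(u_n-1/2)$. Here $u_n-1/2$ is $0$ until $M$ has halted and $\eta/2$ afterwards, which proves (c). ∎

## IV. Conclusions

The threshold problem for zero-reachability is decidable for one uncontrolled counter. It is undecidable with a second counter, and it is undecidable with a controller even when there are no control states. For the quantities that can be approximated [1], [6], [8], strict comparison with a threshold is semi-decidable, so it is exactly as hard as the halting problem.

Two related questions are not settled here. The first is the threshold problem for $\mathcal Z_{all}$ in pMC with a single control state, that is, for an ordinary random walk in an orthant. The second is whether optimal strategies in general solvency games can be computed. In the games constructed above they can, although the value cannot be compared with a threshold.

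## Appendix A. Proofs of Section III-A

*Proof of Theorem 2.* In each case we simulate a deterministic machine and keep a sign in the control, initially $\eta$. The states *quit*, *yes* and *no* are entered as in Section III-A, but *yes* and *no* are now absorbing. Each simulated instruction quits with probability at least $1/3$, so the simulation ends almost surely.

Let $S$ be the sign with which a halting state is reached, and let $S=0$ if the run quits. Then *yes* is reached with probability $(1+\mathbb E[S])/2$. It suffices to show that $\eta\,\mathbb E[S]$ is positive if $M$ halts and zero otherwise. As in Lemma 1, we follow the *signed distribution* of the simulated configurations, which evolves linearly.

**(a) pVASS.** The counters now hold $c_1,c_2$ themselves, starting from zero, and runs are not stopped at zero. Implement "try $\pm i$" by two rules of weight one. The first performs the requested update and continues, and the second quits. A decrement is disabled at zero, so the run then quits with certainty. In branch 1 of a test, replace $2/9$ by $1/4$.

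An increment passes mass $1/2$ to the correct successor. If $c_i=0$, only branch 1 passes mass, namely $1/12$. If $c_i>0$, branches 1 and 2 cancel, and branch 3 passes mass $1/6$. The argument of Lemma 1 applies.

**(b) Lossy channels.** Such a system has a finite control and a FIFO channel, initially empty. Each weighted rule changes the control state and either sends a message, receives a specified message from the head of the channel, or leaves the channel alone. In a step, an enabled rule is chosen in proportion to its weight. Then each message in the channel is lost independently with probability $\lambda$.

Deterministic machines with one reliable queue simulate Turing machines [5], [9]. So from $M$ we can compute such a machine over the alphabet $\{a,b\}$ that halts iff $M$ does, never reads from an empty queue, and empties the queue before halting. We add a third message $\#$ and use the following rules, all of weight one.

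- To append a letter $s$: send $s$; or send $\#$ and flip the sign; or quit.
- To read a letter: receive $a$ or receive $b$, and continue accordingly; or quit.

Write signed distributions of channel contents as polynomials in the non-commuting variables $a,b,\#$. Suppose the reliable machine has queue $s_1\cdots s_l$ after $n$ steps. We claim that the signed distribution after $n$ steps is concentrated on its current instruction, and is a positive multiple of
$$\eta\,(s_1-\#)(s_2-\#)\cdots(s_l-\#).$$

This holds initially. Appending $s$ multiplies the polynomial on the right by $(s-\#)/3$. When reading, the words that begin with $\#$ lead to *quit*, and those that begin with $s_1$ continue with probability $1/2$. This deletes the first factor. Message loss substitutes $(1-\lambda)s+\lambda$ for each variable $s$. It therefore multiplies each factor $s_i-\#$ by $1-\lambda>0$. This proves the claim.

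So a halting state receives non-zero signed mass only if the reliable machine halts, and only at that step. At that step $l=0$, and the mass is a positive multiple of $\eta$.

**(c) Noisy tapes.** Such a machine is a Turing machine with weighted probabilistic transitions, started on a blank tape. After every step, each cell is independently overwritten, with probability $\varepsilon$, by a uniformly chosen tape letter.

From $M$, construct a deterministic one-tape machine that halts iff $M$ does and has the following properties. Its non-halting states are *reading* or *blind*. The transition of a blind state does not depend on the scanned letter. Along the noise-free run, the state is blind exactly when the scanned cell holds the blank $\square$. If the machine halts, the tape is blank. To achieve this, keep the used cells as a non-blank interval with marked ends, so that the control knows when the head leaves the interval, and erase the interval before halting.

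In each step, the noisy machine quits with probability $1/2$. It also quits if it scans $\square$ in a reading state. Otherwise it performs the deterministic transition, with one change. If a letter $s\ne\square$ is to be written, then with probability $1/2$ it writes $\square$ instead and flips the sign.

We claim that the signed distribution after $n$ steps is concentrated on the correct state and head position, and is a positive multiple of $\eta\bigotimes_j\nu_j$ on the tape. Here $\nu_j=\delta_s-\delta_\square$ if cell $j$ holds $s\ne\square$ in the noise-free run, and $\nu_j$ is a probability distribution otherwise.

This holds initially. In a reading state, only the term $\delta_s$ of the scanned cell continues. In a blind state, the factor of the scanned cell is summed out and contributes $1$. Writing installs the factor $(\delta_s-\delta_\square)/2$, or $\delta_\square$ if a blank is written. Noise maps probability distributions to probability distributions, and multiplies each of the finitely many factors $\delta_s-\delta_\square$ by $1-\varepsilon>0$. This proves the claim.

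So a halting state receives non-zero signed mass only at the step at which the noise-free machine halts. All $\nu_j$ are then probability distributions, and the mass is a positive multiple of $\eta$. ∎

## Appendix B. Proofs of Section III-B

*Proof of Theorem 3, parts (c)–(e).* By Lemmas 2(c) and 3, $\sup\mathbb E[\varphi(W)]$ in $\mathcal D_\varphi$ encodes halting for each of the listed payoffs.

**(c)** Take $\varphi=\pm\max(W,0)$. Replace *stop* by a cycle that decrements the counter once every two steps. If the initial phase takes $n$ steps, the run terminates after exactly $n+(n+1)+\max(W,0)$ steps. Since $\mathbb E[n]=2$, the expected termination time is $5+\mathbb E[\max(W,0)]$ under every strategy. The two signs of $\varphi$ give the maximum and the minimum.

**(d)** Take $\varphi=\max(W,0)$. In *stop*, let the controller choose between two absorbing states, one of which is *goal*. It is optimal to choose *goal* exactly when $W>0$. So the maximal partial expectation is $V=\sup\mathbb E[\max(W,0)]$. Its threshold $\theta$, given by Lemma 3, is positive.

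Now add an initial random choice. With probability $\theta/(1+\theta)$, the run ends in *goal* with $W=-1$. Otherwise it enters the MDP just described. The maximal partial expectation becomes $(V-\theta)/(1+\theta)$. Under every strategy, the probability of *goal* lies between $\theta/(1+\theta)$ and $1$. Hence the maximal conditional expectation has the sign of $V-\theta$, and it encodes halting with threshold $0$.

**(e)** Take $\varphi=\min(W,0)$. Run $\mathcal D_\varphi$ with probability $1/4$, and otherwise stop with $W=0$. Under every strategy, the lower half of the distribution consists of all negative outcomes and part of the atom at zero. Its mean is $\frac12\mathbb E[\min(W,0)]$, where the expectation is taken in $\mathcal D_\varphi$. ∎
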